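\documentclass[11pt, letterpaper]{article}
\usepackage[ruled, vlined, linesnumbered]{algorithm2e}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{enumerate}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\dis}{\mathtt{dis}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\op}[1]{\textnormal{\textsc{#1}}}
\SetKwProg{Fn}{Function}{:}{}
\DontPrintSemicolon

\title{Directed Single-Source Shortest Paths in Linear Time\\ Below $n\log n$ Edges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a Las Vegas algorithm for single-source shortest paths (SSSP) in directed graphs with non-negative real weights, with expected running time $O(m+n(\log n\log\log n)^{4/5})$ in the comparison-addition model. This lowers the exponent of the logarithm in the $O(m+n\log n)$ bound of Fredman and Tarjan while keeping the cost per edge constant. The algorithm is optimal whenever $m\geq n(\log n\log\log n)^{4/5}$. It improves the $O(m\sqrt{\log n}+\sqrt{mn\log n\log\log n})$ bound of [Duan, Mao, Shu, Yin 2026] by a power of $\log n$ whenever $m\geq n\log^{3/10+\varepsilon}n$.
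\end{abstract}

\section{Introduction}

In the single-source shortest path (SSSP) problem we are given a directed graph with $n$ vertices and $m$ edges of non-negative real weight, and must find the distance of every vertex from a source $s$. The weights may only be added and compared.

Dijkstra's algorithm \cite{Dij59} with Fibonacci heaps \cite{FT87} takes $O(m+n\log n)$ time. Duan, Mao, Mao, Shu and Yin \cite{DMMSY25} were the first to beat this on sparse directed graphs, with $O(m\log^{2/3}n)$ time. Duan, Mao, Shu and Yin \cite{DMSY26} then reached $O(m\sqrt{\log n}+\sqrt{mn\log n\log\log n})$. For $m=O(n)$, Grishin and Zabokritskiy \cite{GZ26} lowered this to $O(n\sqrt{\log n}(\log\log n)^{1/4})$, and Cai \cite{Cai26} obtained nearly the same bound. For denser graphs, the best claim we know of is that of the unrefereed C-HD proof package, which is discussed in \cite{GZ26}. As we understand it, the claim is $O(m\log(2+m/n)+m^{1/3}(n\log n)^{2/3})$ for $m$ up to about $n\log^{3/4}n$. We have not checked it and do not use it.

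All of these newer bounds have a superconstant cost per edge. To our knowledge, linear time for general directed graphs was known only when $m=\Omega(n\log n)$. We show that the sorting term can be reduced at no extra cost per edge.

\begin{theorem}\label{thm:main}
There is a Las Vegas algorithm in the comparison-addition model that computes all distances from a source, in any directed graph with non-negative real weights, in expected time
\[O\bigl(m+n(\log n\log\log n)^{4/5}\bigr).\]
\end{theorem}

For $m=n\log^\alpha n$ with fixed $0<\alpha<1$, the bounds have the form $n\log^{\beta+o(1)}n$ with the following exponents.
\begin{center}
\begin{tabular}{c|cccc}
 & \cite{FT87} & \cite{DMSY26} & C-HD ($\alpha\le 3/4$) & Theorem~\ref{thm:main}\\ \hline
$\beta$ & $1$ & $1/2+\alpha$ & $(2+\alpha)/3$ & $\max\{\alpha,4/5\}$
\end{tabular}
\end{center}
Thus Theorem~\ref{thm:main} improves on \cite{DMSY26} for $\alpha>3/10$ and on all three bounds for $2/5<\alpha<1$. It is optimal for $\alpha>4/5$.

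The theorem falls short of $O(m+n\sqrt{\log n})$, which would dominate all the bounds above. In particular it gives no improvement for $m=O(n)$. Also, unlike the algorithms above, ours is randomized.

\subsection{Technical Overview}

The algorithm of \cite{DMSY26}, following \cite{DLWX18}, has about $(\log n)/t$ layers of recursion. In each layer, local searches gather the frontier into connected groups, and only one key per group is partially sorted, at cost $O(t)$. We keep this idea. An edge can then cost $\Theta(t)$ in two ways. It may lower a label, or it may hold a group together while its endpoints go to different recursive calls. We make both events rare.

We sample some vertices as \emph{hubs}. A vertex does not take part in local searches at once. It first \emph{waits} in the queues of adjacent hubs, and only the minimum of each queue is partially sorted. Each step of this sorting is charged to the vertex attaining the minimum, and a vertex that has been charged enough leaves the queue.

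Suppose the hub is closer to the source than the waiting vertex. Then the step brings us closer to settling the hub, which can happen only $O(\log n)$ times, however many vertices wait there. So a vertex usually outlasts its hub or else is closer to the source than the hub. This has two consequences.
\begin{itemize}
\item After waiting at its sampled in-neighbors, a vertex has received labels along a random sample of its useful in-edges. Few other edges can improve on these.
\item After waiting at its lightest hub out-neighbor, a vertex has few lighter out-edges to unsettled vertices. Local searches stop at hubs, so they need only these edges.
\end{itemize}

To count sorting steps we use a priority structure that we call a \emph{ladder}. It needs no distance bounds for recursive calls, so there are no partial executions. In exchange, a $1/r$ fraction of its steps may be premature, and an update costs $O(\log r)$. We use a sequence of ladders in which $r$ grows as the number of label changes falls, so the total cost is linear.

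The exponent arises as follows, ignoring factors of $\log\log n$. With hubs sampled at rate $1/k$, waiting costs $(\log n)/k$ per vertex and leaves about $k$ out-edges per vertex, each of which may cost $t$. A search for $k$ vertices costs $k^2$ and is repeated in each layer. The sum $(\log n)/k+kt+k^2(\log n)/t$ is balanced by $k=\log^{1/5}n$ and $t=k^3$.

\subsection{Related Works}

For undirected graphs, Pettie and Ramachandran \cite{PR05} beat the sorting bound when the ratio of the weights is moderate. Duan, Mao, Shu and Yin \cite{DMSY23} did so for arbitrary weights, and our use of distances stored for a small ball is borrowed from them. Their bound was improved by Kadria and Roditty \cite{KR26}, and Gholami and Hajiaghayi \cite{GH26} obtained expected time $O(m+n\log\log\log n)$. These results rely on the symmetry of distances.

Filtering edges through a random sample is in the spirit of Karger, Klein and Tarjan \cite{KKT95}. The ladder uses unsorted blocks, as in \cite{DMMSY25}, and trades errors for speed, as the soft heap \cite{Cha00} does.

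\section{Preliminaries}

Let $G=(V,E)$ have weights $w_{uv}\ge0$, and let $\dis(v)$ be the distance from $s$ to $v$. In linear time we remove loops, parallel edges and unreachable vertices. If $m\geq n\log n$, or $n$ is below a suitable constant, we run Dijkstra's algorithm. Logarithms are binary.

\subsection{Degree Reduction}

Let $\delta=\max\{3,\lceil m/n\rceil\}$. As in \cite{Fre83,DMSY26}, replace each vertex of total degree $g>\delta$ by a directed zero-weight cycle of $\lceil g/\delta\rceil$ vertices, each receiving at most $\delta$ of its edges. This preserves distances and leaves at most $3n$ vertices, with in- and out-degrees at most $\delta+1$. From now on $n$ and $m$ refer to the new graph.

Let $\Lambda=\lceil\log\log n\rceil$, and let $k$ be the least power of two with $k^5\geq\Lambda\log n$. Let $\Delta$ be the least power of two that is at least $\max\{k^4,\delta+1\}$. Then
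\[k^4\le\Delta=O(\log n),\qquad \Delta\le k^5,\qquad m\le n\Delta,\]
and $O(n\Delta)$ is within the bound of Theorem~\ref{thm:main}. We also set
\[t=\lceil k^3/\Lambda\rceil,\qquad L=\lceil (2\log n)/t\rceil=O(k^2),\qquad I=Lt=O(\log n),\qquad J=\log k.\]

\subsection{Comparison-Addition Model}

Adding or comparing two reals takes unit time, and nothing else is done with reals. Indices and counters have $O(\log n)$ bits. We use linear-time selection \cite{BFPRT73} and Fibonacci heaps \cite{FT87}. In a Fibonacci heap with $a$ entries, insertion, finding the minimum and decreasing a key take $O(1)$ amortized time, and deletion takes $O(\log a)$.

\subsection{Tie-Breaking}

Number the vertices and replace $w_{uv}$ by the triple $(w_{uv},1,v-u)$. Triples are added coordinatewise and compared lexicographically. Every weight is now positive. A path from $s$ to $v$ has third coordinate $v-s$, so \emph{distinct vertices have distinct distances}. The first coordinates are the original distances.

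\subsection{Labels, Rounds and Epochs}

Each vertex has two labels $h[v]\geq d[v]\geq\dis(v)$, each of which is $\infty$ or the length of a walk from $s$ to $v$. Both start at $0$ for $s$ and at $\infty$ otherwise. The label $d[v]$ is the best value known, and $h[v]$ is used for scheduling. A decrease of $h[v]$ is called a \emph{signal}.

A vertex becomes \emph{settled} when we declare $d[v]$ final and relax its out-edges. An unsettled vertex is \emph{pinned}, \emph{waiting} or \emph{ready}. Pinned and waiting vertices are called \emph{terminals}. Each unsettled vertex has a \emph{radius} $\rho(v)\ge0$, which is $0$ for terminals, and a \emph{deadline}
\[\kappa(v)=h[v]+\rho(v).\]
Pinned vertices are kept in one Fibonacci heap, keyed by $h$, until they are settled.

The algorithm runs in \emph{rounds}. Each round has a \emph{clock} value $\tau$, which increases strictly from round to round. Initially $\tau=-\infty$. For $0\le i\le I$, cut the rounds into consecutive intervals of $2^i$ rounds, called the \emph{epochs of level $i$}. For an epoch $X$, let $\tau_X$ be the clock in its last executed round. This value is used only in the analysis.

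We analyze the run up to round $2^I-1$, so the epoch of level $I$ never ends. We will see that the algorithm always stops earlier.

\section{The Main Result}

Theorem~\ref{thm:main} follows from the next lemma.

\begin{lemma}\label{lem:main}
On the preprocessed graph, Algorithm~\ref{alg:main} always returns the correct distances, and its expected running time is $O(n\Delta)$.
\end{lemma}

\subsection{Data Structure}

A \emph{ladder} stores \emph{items}, each with a key (possibly $\infty$) and a level in $\{0,\dots,I\}$. The user may \op{Insert} an item at any level, \op{Delete} it, and \op{Decrease} or \op{Increase} its key. The ladder interacts with the rounds as follows.
\begin{itemize}
\item Between rounds it reports an \emph{alarm}, which exceeds the last clock value and is at most every key. The next clock value must not exceed the alarm.
\item An item with key at most $\tau$ is \emph{due}. The ladder lists the due items, and the user must leave none at the end of the round.
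\item After receiving the new clock, the ladder \emph{ticks} some items that are not due, one at a time. A tick \emph{at level $i$} moves an item from level $i\geq1$ to level $i-1$. The user may perform operations after each tick.
\item If the epochs of levels $0,\dots,j$, and no others, end with a round, then all items at these levels are \emph{lifted} to level $j+1$. The user must first delete the items that were inserted at a level at most $j$.
\end{itemize}
A tick at level $i$, during the level-$i$ epoch $X$, is \emph{true} if the key at that moment is at most $\tau_X$. Otherwise it is \emph{false}.

\begin{lemma}[Ladder]\label{lem:ladder}
For every power of two $r$ with $4\le r\le k^5$, there is a deterministic ladder \emph{of ratio $r$} with the following properties. Let $U$ count the calls of \op{Insert}, \op{Decrease} and \op{Increase}, let $D$ count the calls of \op{Increase} and \op{Delete}, and let $T$ count the ticks.
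\begin{enumerate}[(a)]
\item An item ticks at level $i$ at most twice in an epoch of level $i$.
\item At most $(U+2T)/r$ ticks are false.
\item In all but $(U+2T)/\log n$ of the rounds whose clock equals the alarm, some item is due at the start of the round.
\item If $U+T=n^{O(1)}$, the total time is $O((U+T)\log r+D\Lambda)$, plus $O(\Lambda)$ amortized per round.
\end{enumerate}
\end{lemma}

We prove this in Appendix~\ref{app:ladder}.

\subsection{Waiting at Hubs}

Each vertex independently draws $\pi(v)$ uniformly from $\{1,\dots,\Delta\}$. This is the only randomness. There are $J+1$ \emph{rooms}. Room $j$ has a sampling rate $p_j$, a set $R_j=\{v:\pi(v)\le p_j\Delta\}$, a \emph{quota} $q_j$, and its own ladder of ratio $r_j$:
\begin{center}
\begin{tabular}{c|ccc}
 & $p_j$ & $q_j$ & $r_j$\\ \hline
$1\le j\le J$ & $2^j/\Delta$ & $\Delta/4^j$ & $4^j$\\
$j=J+1$ & $\Lambda/k$ & $\Delta$ & $4$
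\end{tabular}
\end{center}
The vertices of $R=R_{J+1}$ are the \emph{hubs}, and every $R_j$ is contained in $R$. Hubs are pinned from the start. The other vertices go through the rooms in order.

In room $j$, every unsettled $c\in R_j$ has a \emph{queue}. This is a Fibonacci heap of the vertices waiting at $c$ in that room, keyed by $h$. The queue is an item of the room's ladder, inserted initially at level $I$. Its key is the minimum key in the queue, or $\infty$ if the queue is empty.

The procedure $\op{NextWait}(v)$ chooses where $v$ waits.
\begin{itemize}
\item In room $j\le J$, the vertex $v$ joins the queue of an unsettled \emph{in-neighbor} in $R_j$ at which it has not yet waited in this room. If there is none, it proceeds to room $j+1$.
\item In room $J+1$, it takes its lightest \emph{out-edge} leading to an unsettled hub, and joins the queue of that hub. If there is none, $v$ is \emph{released} without a guard.
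\end{itemize}
When a non-empty queue ticks, we \emph{charge} a vertex attaining its key. A wait in room $j$ is \emph{paid} once it has received $q_j$ charges, and the vertex $v$ then leaves the queue. If $j\le J$, we call $\op{NextWait}(v)$. If $j=J+1$, then $v$ is released with the hub as its \emph{guard}. A wait also ends when the vertex or the hub is settled.

\paragraph{Release.}
We keep a list $Z$ of vertices to be settled in the current round. To release $v$, scan its out-edges and add to $Z$ every unsettled head $y$ with $d[y]\le\tau$. Select the edge to the guard and all lighter out-edges whose heads have $d[y]>\tau$. If there is no guard, select all out-edges whose heads have $d[y]>\tau$.

If more than $4k$ edges are selected, then $v$ \emph{overflows} and is pinned. Otherwise $v$ becomes ready and begins a \emph{session}, during which the selected edges are \emph{active}. The session ends when $v$ or its guard is settled. In the latter case $v$ returns to room $J+1$, with radius $0$.

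\subsection{Balls and Pieces}

To compute the \emph{ball} of a ready vertex $v$, run Dijkstra's algorithm from $v$ on the unsettled vertices, using only active edges. Stop on extracting a terminal or the $k$-th vertex. The ball consists of the extracted vertices $y$, their distances $x_v(y)$ from $v$, and the search tree on them. Set $\rho(v)$ to the distance of the vertex at which the search stopped, or to $\infty$ if it ran out of vertices. This takes $O(k^2)$ time.

To \emph{push} from $v$ is to set $d[y]\gets\min\{d[y],h[v]+x_v(y)\}$ for all $y$ in its most recent ball. A push takes $O(k)$ time and changes no label $h$.

Ready vertices are scheduled by one more ladder, the \emph{main ladder}, of ratio $k^5$. For $0\le\ell\le L$, an \emph{epoch of layer $\ell$} is an epoch of level $\ell t$. Its \emph{children} are the epochs of layer $\ell-1$ inside it.

\paragraph{Pieces.}
The current epoch of each layer $\ell\in\{1,\dots,L\}$ has a collection of \emph{pieces}, initially empty. A piece is a sequence of at most $4k$ vertices, with repetitions allowed. Two consecutive entries form a \emph{step}, and are joined, in one direction or the other, by an edge that was active at some time.

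A vertex occurring in a piece is \emph{marked} in that layer, and one of its occurrences is fixed as its \emph{home}. Some ready vertices are \emph{members} of the piece containing their home.

A piece is \emph{open} or \emph{closed}. A closed piece of layer $\ell$ has an item in the main ladder, inserted at level $\ell t$. Its key is the minimum deadline of its members, or $\infty$ if it has none. An open piece has no item, and its members are handled in lower layers.

Every ready vertex is in some layer, where it is in one of three positions. It has a \emph{single} item of its own with key $\kappa(v)$, or it is \emph{docked} at a terminal, or it is a member of a closed piece. A session begins in an extra layer $L+1$, with ball $\{v\}$, radius $0$, and a single item at level $I$. The following procedures move vertices between these positions.

\begin{description}
\item[$\op{Enter}(v,\ell)$.] Put $v$ in layer $\ell$, compute its ball, and push from $v$. Record the ball with the current epoch of layer $\ell$. If the search stopped at a terminal $z$, dock $v$ at $z$ and call $\op{Signal}(z,\kappa(v))$ (Algorithm~\ref{alg:settle}). Otherwise insert a single item for $v$ at level $\ell t$.

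When a terminal becomes ready or is settled, each vertex docked at it is \emph{undocked}: it receives a single item at level $\ell t$, where $\ell$ is its layer.

\item[$\op{Attach}(v)$.] Let $\ell$ be the layer of $v$.
\begin{enumerate}
\item If no vertex of the ball of $v$ is marked in layer $\ell$, create an \emph{open} piece from an Euler tour of its search tree. Otherwise, take a marked vertex $y$ of the ball whose tree path from $v$ contains no other marked vertex. At the home of $y$, splice in the walk from $y$ to $v$ and back along this path.
\item Make $v$ a member of the piece containing its home.
\item If the piece now has more than $4k$ entries, \emph{split} it in the middle. Both halves inherit its status, and if it was closed, its item is replaced by two new ones.
\item If the piece of $v$ is open, call $\op{Enter}(v,\ell-1)$. Otherwise decrease its key if needed.
\end{enumerate}
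\end{description}

Ticks of the main ladder are handled as follows.
\begin{itemize}
\item When the single item of $v$ ticks, delete it. Call $\op{Enter}(v,L)$ if $v$ is in layer $L+1$, and $\op{Attach}(v)$ otherwise. Single items of layer $0$ are at level $0$ and never tick.
\item When a closed piece of layer $\ell$ ticks at level $(\ell-1)t$, delete its item, declare it open, and call $\op{Enter}(v,\ell-1)$ for every member $v$. We call this an \emph{opening}; the creation of a piece does not count as one. Ticks at higher levels need no action.
\end{itemize}

When the session of $v$ ends, we delete its single item or remove it from its dock, and cancel all its memberships. If it belonged to a closed piece, we delete the item of that piece and insert a new one. The sequences of vertices are not changed.

\subsection{The Algorithm}

Algorithm~\ref{alg:settle} changes labels and settles vertices, and Algorithm~\ref{alg:main} is the main loop. We distinguish \emph{edge signals}, sent by \op{Settle} along an edge, from \emph{dock signals}, sent by a docked vertex to its terminal. Ready vertices receive only edge signals.

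\begin{algorithm}[ht]
\caption{Signals and settling}\label{alg:settle}
\Fn{$\op{Signal}(v,x)$}{
  \If{$x<h[v]$}{
    $h[v]\gets x$; $d[v]\gets\min\{d[v],x\}$\;
    \lIf{$v$ is ready}{push from $v$}
    \lIf{$v$ is docked at $z$}{$\op{Signal}(z,\kappa(v))$}
    \lElse{decrease, as needed, the keys of the heap entry and the item holding $v$}
  }
}
\Fn{$\op{Settle}(y)$}{
  Remove $y$ from the pinned heap, or end its wait or session\;
  Declare $y$ settled and undock all vertices docked at $y$\;
  \ForEach{edge $(y,v)$ with $v$ unsettled}{
    $d[v]\gets\min\{d[v],d[y]+w_{yv}\}$\;
    \lIf{$d[v]\le\tau$}{add $v$ to $Z$}
    \lElse{$\op{Signal}(v,d[y]+w_{yv})$}
  }
  \ForEach{$v$ that waits at $y$, or is ready with guard $y$}{
    End the wait or session of $v$\;
    \lIf{$d[v]\le\tau$}{add $v$ to $Z$}
    $\op{NextWait}(v)$\;
  }
  Delete the items of the queues of $y$, if any\;
}
\end{algorithm}

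\begin{algorithm}[ht]
\caption{Main algorithm}\label{alg:main}
Pin the hubs; put every other vertex $v$ in room $1$ and call $\op{NextWait}(v)$\;
\While{the minimum $a$ of all alarms and all keys of pinned vertices is finite}{
  \tcp{Phase 1: ticks}
  $\tau\gets a$; pass the new clock to all ladders, then handle all their ticks\;
  \tcp{Phase 2: settling}
  Let $\ell^*$ be the highest layer whose epoch ends with this round\;
  \ForEach{ball recorded with the current epoch of a layer $\ell\le\ell^*$}{
    Add to $Z$ its unsettled vertices $y$ with $d[y]\le\tau$\;\label{line:sweep}
  }
  \While{some unsettled $y$ is in $Z$, attains the key of a due item, or is pinned with $h[y]\le\tau$}{
    $\op{Settle}(y)$\;
  }
  \tcp{Phase 3: ending epochs}
  Discard the pieces, marks, single items and dockings of layers $0,\dots,\ell^*$\;
  Close every open piece of layer $\ell^*+1$, and put its members in that layer\;
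  Let all ladders perform their lifts\;
}
\Return $d$\;
\end{algorithm}

\subsection{Observations on the Algorithm}

Ticks, charges and ball computations occur only in Phase~1, and vertices are settled only in Phase~2. A vertex that moves up in Phase~3 keeps its most recent ball and radius.

\begin{observation}\label{obs}
The following hold.
\begin{enumerate}
\item A ready vertex in layer $\ell$ is a member of an open piece in each of the layers $\ell+1,\dots,L$, and of no piece below layer $\ell$. In particular, it belongs to at most one closed piece.
\item The key of an item of the main ladder never increases.
\item No item is due at the end of a round.
\item Between rounds, every deadline is at least the key of some item or pinned vertex.
\end{enumerate}
\end{observation}

\begin{proof}
A vertex descends from a layer $\ell\le L$ only as a member of an open piece. That piece stays open until the current epoch of layer $\ell-1$ ends, and Phase~3 then moves the vertex back up. This gives (1). It also shows that every vertex losing its position in Phase~3 gets a new one in a closed piece.

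A vertex does not change its radius while it has a single item or belongs to a closed piece. When a closed piece loses a member, its item is replaced. This gives (2).

No item is due after Phase~2. A member $v$ of a piece closed in Phase~3 has recorded a ball with the ending epoch of layer $\ell^*$. It survived line~\ref{line:sweep}, and later edge signals carried values above $\tau$. So $h[v]>\tau$, which gives (3).

Statement (4) is immediate unless $v$ is docked at some $z$. In that case $\kappa(v)\geq h[z]$, and $z$ is pinned or in a queue.
\end{proof}

\subsection{Correctness Analysis}

\begin{lemma}[Balls]\label{lem:ball}
Suppose the ball of $v$ is computed in some round and has radius $\rho$. Let $P$ be a path from $v$ to $y$ of length $x<\rho$, all of whose vertices are unsettled at the end of that round. Then $y$ is in the ball, $x_v(y)\le x$, and $y$ is not a hub.
\end{lemma}

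\begin{proof}
Every vertex that the search reaches at distance less than $\rho$ is extracted before the search stops. It is therefore ready, and its active edges are scanned. By induction along $P$, it suffices to show that if this applies to a vertex $u$ of $P$, then the next edge $(u,u')$ of $P$ is active.

Suppose it is not. When $u$ was last released, $d[u']$ exceeded the clock, since otherwise $u'$ would have been settled by the end of that round. So $u$ has a guard $c$ with $w_{uc}<w_{uu'}$. The guard of a ready vertex is unsettled in Phase~1. Hence the search reaches the terminal $c$ at distance less than $x<\rho$, a contradiction.
\end{proof}

\begin{lemma}[Correctness]\label{lem:correct}
At the start of a round with clock $\tau$, every vertex $y$ with $\dis(y)<\tau$ has $d[y]=\dis(y)$, and is already settled if it is a hub. Every settled vertex has $d[y]=\dis(y)\le\tau$. When the algorithm stops, $d[y]=\dis(y)$ for all $y$.
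\end{lemma}

\begin{proof}
We use induction on the rounds, and treat termination as the start of a round with $\tau=\infty$. By Observation~\ref{obs}(4), all deadlines are at least $\tau$ at the start of the round.

Let $y$ be unsettled with $\dis(y)<\tau$. On a shortest path to $y$, take the longest suffix consisting of unsettled vertices. Let $v$ be its first vertex and $x$ its length. Either $v=s$ or the predecessor of $v$ is settled, so $h[v]=\dis(v)$. Then
\[h[v]+x=\dis(y)<\tau\le h[v]+\rho(v),\]
so $x<\rho(v)$. Thus $v$ is ready and has a computed ball. By Lemma~\ref{lem:ball}, $y$ is not a hub and $x_v(y)\le x$. We push from $v$ whenever its ball or $h[v]$ changes, so $d[y]\le h[v]+x=\dis(y)$.

A vertex is settled only when $d[y]\le\tau$. If $\dis(y)<d[y]$ at that moment, then $\dis(y)<\tau$, contrary to what we just proved.
\end{proof}

\subsection{Time Analysis}

In this section, vertices still unsettled at the end of the run are regarded as settled in its last round. Let $N$ be $n$ plus the number of releases. There are at most $N$ sessions, and at most $4kN$ edges are ever active. Let $F$ be the number of false ticks of the main ladder. We call an attachment or an opening true or false according to the tick that caused it.

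We first bound the work on ready vertices in terms of $N$. These bounds hold for every outcome of the sampling.

\begin{lemma}[True ticks]\label{lem:true}
Let $X$ be an epoch of layer $\ell\geq1$.
\begin{enumerate}
\item After a true attachment of $v$ in layer $\ell$ during $X$, all vertices of its ball are settled in $X$.
\item After a true opening of a piece of $X$ during a child $Y$ of $X$, some vertex of the piece is settled in $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the ball was computed during $X$, on unsettled vertices, and recorded with $X$. At the time of the attachment each of its vertices has $d[y]\le h[v]+\rho(v)\le\tau_X$. So it is settled in the last round of $X$ at the latest, by line~\ref{line:sweep}.

In (2), some member $v$ has $d[v]\le\kappa(v)\le\tau_Y$. The opening records with $Y$ a ball containing $v$, and the same argument applies.
\end{proof}

The charging to edges in the next proof is adapted from \cite{DLWX18,DMSY26}.

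\begin{lemma}[Pieces]\label{lem:pieces}
There are at most $NL+F$ attachments, and $O(k(N+F))$ splits and openings.
\end{lemma}

\begin{proof}
Within one session, a vertex is attached at most once in each epoch of a given layer. By Lemma~\ref{lem:true}, a session therefore has at most one true attachment per layer. This gives the first bound.

True attachments mark a vertex only in epochs in which it is settled, so they create at most $nL$ marks. False attachments create at most $kF$. Each mark adds at most two entries to a piece. A newly created or newly split piece has at most $3k$ entries, so it must gain more than $k$ before it splits. Hence there are at most $2nL/k+2F$ splits. We regard the two halves of a split as new pieces.

There are at most $F$ false openings. Consider a true opening of a piece $P$ of $X$, during the child $Y$. Some vertex of $P$ is settled in $Y$.

\emph{Case 1: some other vertex of $P$ is not settled in $Y$.} Then $P$ has a step with exactly one endpoint settled in $Y$, and we assign the opening to that step. The piece containing the step stays open until $Y$ ends. So each step is assigned at most two openings, one for each endpoint.

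False attachments create at most $2kF$ steps. Any other step has both endpoints settled in $X$. If it is assigned an opening, they are settled in different children of $X$, and then the underlying edge determines $X$. Within $X$ an edge gives at most two steps, since it is used only by the attachment that marks its tail. So this case accounts for at most $4kF+16kN$ openings.

\emph{Case 2: all vertices of $P$ are settled in $Y$.} This happens at most once per piece, because a piece only gains entries and is opened at most once per child. There are $O(nL/k+F)$ pieces created by a split, by a false attachment, or by a true attachment whose ball has $k$ vertices.

It remains to consider a piece created by a true attachment of a vertex $v$ with a smaller ball. The deadline of $v$ was finite, so its search stopped at a terminal $z$, which belongs to $P$. The piece was created open, hence in a child earlier than $Y$. As $z$ is settled in $Y$, it was unsettled at that time. So $v$ was undocked because $z$ was released, during $X$ and before $Y$.

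This release and the settling of $z$ lie in different children of $X$, so the release determines $X$. At most one piece is created in $X$ from a ball containing $z$, since $z$ is marked afterwards. Thus there are at most $N$ such openings.

The lemma follows from $L=O(k^2)$.
\end{proof}

\begin{lemma}[Ready vertices]\label{lem:ready}
Let $\Sigma$ be the number of signals received by ready vertices. Then $F=O(N)$, and $O(k^2N)$ balls are computed. Apart from the cost per round, the time spent on balls, pushes, pieces and the main ladder is $O(k^4N+k\Sigma)$.
\end{lemma}

\begin{proof}
We compute at most one ball at the start of each session, one per attachment, and $4k$ per opening. By Lemma~\ref{lem:pieces}, the number of balls is $B=O(k^2(N+F))$. There are at most $B+N$ single items, and each ticks at most once.

Suppose the item of a piece has a true tick at level $i$, in the level-$i$ epoch $W$. Its key never increases, so it is deleted by the end of Phase~2 of the last round of $W$. Hence all its true ticks at level $i$ lie in $W$, and there are at most two by Lemma~\ref{lem:ladder}(a). The item uses at most $t+1$ levels, so it has at most $2(t+1)$ true ticks.

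Moreover, $W$ lies within the epoch that owns the piece, so such an item is not discarded in Phase~3. It is deleted by an opening, a split or the end of a session. By Observation~\ref{obs}(1) and Lemma~\ref{lem:pieces}, there are $O(k(N+F))$ such items.

For the main ladder we thus have
\[T=O(tk(N+F)),\qquad U\le\Sigma+O(k^2(N+F)).\]
Since $\Sigma\le m\le k^5N$ and $t\le k^3$, Lemma~\ref{lem:ladder}(b) gives $F\le N+O((N+F)/k)$. For large $n$ this implies $F=O(N)$.

The balls cost $O(k^2B)=O(k^4N)$. The ladder costs $O((U+T)\Lambda)=O(k^4N+\Lambda\Sigma)$, because $t\Lambda=O(k^3)$. A push, an attachment, a split, the closing of a piece, and a scan on line~\ref{line:sweep} each cost $O(k)$. The end of a session costs $O(L+k)$. Discarding a structure costs no more than building it.
\end{proof}

We turn to the rooms. Let $U_j$, $T_j$ and $F_j$ be the numbers of updates (as in Lemma~\ref{lem:ladder}), ticks and false ticks in the ladder of room $j$. There are at most $\Delta|R_j|$ waits in that room. So
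\begin{equation}\label{eq:U}
U_j\le(\text{number of signals received in room $j$})+O(\Delta|R_j|).
\end{equation}
There are at most $m$ edge signals. Each dock signal is caused by a new ball or by a signal to a ready vertex, so there are $\Sigma+O(k^2N)$ of them. In particular,
\begin{equation}\label{eq:crude}
U_j=O(n\Delta+k^2N).
\end{equation}
Call a wait of $v$ at $c$ \emph{early} if $\dis(c)<\dis(v)$, and \emph{late} otherwise.

\begin{lemma}[Waiting]\label{lem:wait}
In room $j$, early waits receive at most $2(I+1)|R_j|+F_j$ charges in total. If $W_j$ late waits receive a charge, then
\[T_j\le4(I+1)|R_j|+2q_jW_j+U_j.\]
\end{lemma}

\begin{proof}
Suppose a true tick at level $i$, in the epoch $X$, is charged to an early wait of $v$ at $c$. Then $\dis(c)<\dis(v)\le h[v]\le\tau_X$. By Lemma~\ref{lem:correct}, the hub $c$ is settled in $X$. So $c$ and $i$ determine $X$, and by Lemma~\ref{lem:ladder}(a) the queue of $c$ has at most $2(I+1)$ such ticks. This proves the first claim.

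Ticks of empty queues are false, so $T_j\le2(I+1)|R_j|+q_jW_j+F_j$. Substituting $F_j\le(U_j+2T_j)/4$ proves the second claim.
\end{proof}

\begin{lemma}[Releases]\label{lem:N}
$N=O(n+|R|(\log n)/\Delta)$, and $\E[N]=O(n)$.
\end{lemma}

\begin{proof}
Suppose $v$ has a late wait at $c$ in room $J+1$. Its next wait, if any, begins in $\op{Settle}(c)$. At that time $\dis(v)<\dis(c)\le\tau$, so $d[v]\le\tau$ by Lemma~\ref{lem:correct}. Thus $v$ is settled in the same phase, without another charge. Hence $W_{J+1}\le n$.

A vertex is released without a guard at most once, and every other release takes $\Delta$ charges. By Lemma~\ref{lem:wait} and \eqref{eq:crude},
\[N\le2n+T_{J+1}/\Delta=O\bigl(n+|R|(\log n)/\Delta+k^2N/\Delta\bigr).\]
The last term is absorbed on the left, since $\Delta\geq k^4$. Finally, $\E|R|\log n=n\Lambda(\log n)/k\le nk^4\le n\Delta$.
\end{proof}

\begin{lemma}[Signals]\label{lem:signals}
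For $1\le j\le J$, let $\Sigma_j$ be the number of edge signals that vertices receive after leaving room $j$. Then $\E[\Sigma_j]$, $\E[U_j]$ and $\E[T_j]$ are all $O(n\Delta/2^j)$, with constants independent of $j$. In particular, $\E[\Sigma]=O(n\Delta/k)$.
\end{lemma}

\begin{proof}
We have $8^j\log n\le k^8\le\Delta^2$ and $W_j\le\Delta|R_j|$. Therefore
\begin{equation}\label{eq:terms}
(I+1)\,\E|R_j|=O\bigl(n2^j(\log n)/\Delta\bigr)=O(nq_j),\qquad q_j\,\E[W_j]\le n\Delta/2^j.
\end{equation}
By \eqref{eq:crude} and Lemmas~\ref{lem:wait} and~\ref{lem:N}, both $\E[U_j]$ and $\E[T_j]$ are $O(n\Delta)$. Lemma~\ref{lem:ladder}(b) gives $\E[F_j]=O(n\Delta/4^j)=O(nq_j)$. Let $b(v)$ be the number of paid early waits of $v$ in room $j$. Each takes $q_j$ charges, so Lemma~\ref{lem:wait} gives $\E\sum_vb(v)=O(n)$.

Fix $v$. If an edge $(y,v)$ sends a signal, then $d[v]>\tau\geq\dis(y)$. By Lemma~\ref{lem:correct}, $\dis(v)\geq\tau$, and since distances are distinct, $\dis(y)<\dis(v)$. List the in-neighbors of $v$ with $\dis(y)<\dis(v)$ as $y_1,y_2,\dots$, in non-decreasing order of $\dis(y)+w_{yv}$. This list does not depend on the sampling. Let $S_i$ be the number of vertices of $R_j$ among $y_1,\dots,y_i$.

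When $v$ leaves room $j$, each listed vertex in $R_j$ has either relaxed its edge to $v$ or hosted a paid early wait of $v$. If $S_i>b(v)$, one of $y_1,\dots,y_i$ has thus relaxed its edge, and $y_i$ cannot send a signal to $v$ afterwards. So every later signal comes from some $y_i$ with $S_i\le b(v)$. For such an index,
\[i\le\frac{2}{p_j}\bigl(b(v)+M(v)\bigr),\qquad\text{where }M(v)=\max_{i\geq0}\,(p_ji/2-S_i).\]
By Lemma~\ref{lem:sample}, $\E[M(v)]\le1$. Summing over $v$ gives $\E[\Sigma_j]=O(n/p_j)=O(n\Delta/2^j)$. No independence between $b(v)$ and $M(v)$ is needed.

Since $\Sigma\le\Sigma_J$, the expected number of dock signals is $O(n\Delta/k+k^2n)=O(n\Delta/k)$. At most $\Sigma_{j-1}$ edge signals are received in room $j$, where $\Sigma_0=m$. Also $\Delta\,\E|R_j|\le nk\le n\Delta/k$. Now \eqref{eq:U} gives the bound on $\E[U_j]$, and Lemma~\ref{lem:wait} with \eqref{eq:terms} gives the bound on $\E[T_j]$.
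\end{proof}

\begin{lemma}[Overflow]\label{lem:overflow}
Each vertex overflows with probability $O(1/\log^2n)$.
\end{lemma}

\begin{proof}
For a vertex $v$, consider the sets
\[A(\theta,\tau)=\{y:(v,y)\in E,\ w_{vy}<\theta,\ \dis(y)>\tau\}.\]
There are at most $(\Delta+1)^2$ of them, and they do not depend on the sampling.

Suppose $v$ overflows at clock $\tau$. Let $\theta$ be the weight of the edge to its guard, or $\infty$ if it has none. The vertices of $A(\theta,\tau)$ are unsettled, so by the choice of the guard none is a hub. By Lemma~\ref{lem:correct}, every selected head other than the guard has distance at least $\tau$, and at most one has distance exactly $\tau$. Hence $|A(\theta,\tau)|\geq3k$.

The probability that one of these sets has at least $3k$ vertices and no hub is at most $(\Delta+1)^2e^{-3\Lambda}=O(1/\log^2n)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
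We first count the rounds. Suppose that at the start of a round an item is due or a pinned vertex has key $\tau$. Due items do not tick, and splitting a due piece leaves a due piece, so the round settles a vertex. By Lemma~\ref{lem:ladder}(c), the number of rounds is therefore at most
\[n+\sum(U+2T)/\log n,\]
where the sum is over the $J+2$ ladders. By Lemmas~\ref{lem:ready}--\ref{lem:N} and \eqref{eq:crude}, all the quantities $N$, $U$ and $T$ are at most $n\log^{O(1)}n$ for every outcome of the sampling. Since $2^I\geq n^2$, the algorithm stops before round $2^I-1$. Its output is correct by Lemma~\ref{lem:correct}.

The expected costs are as follows.
\begin{enumerate}
\item Relaxing edges costs $O(m)$, and releases cost $O(\Delta\,\E[N])=O(n\Delta)$.
\item The pinned heap costs $O(1)$ per signal and $O(\log n)$ per pinned vertex. By Lemma~\ref{lem:overflow} and $\E|R|\log n\le n\Delta$, this is $O(n\Delta)$.
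\item For \op{NextWait}, we list the in-neighbors of each vertex in each $R_j$ with $j\le J$, and sort its out-edges to hubs. The lists have expected total length $O(nk+n\Delta\Lambda/k)$. Each entry gives at most one wait. Its share of the sorting, the deletion from the queue, and the resulting \op{Increase} cost $O(\Lambda)$. Passing through the rooms costs $O(J)$ more per vertex. The total is $O(n\Delta)$.
\item By Lemma~\ref{lem:signals}, the other queue and ladder operations in rooms $1,\dots,J$ cost
\[O\Bigl(\sum_{j=1}^J\frac{n\Delta}{2^j}\log r_j\Bigr)=O\Bigl(n\Delta\sum_{j\geq1}\frac{j}{2^j}\Bigr)=O(n\Delta).\]
Room $J+1$ has constant ratio, and costs $O(n\Delta)$ by \eqref{eq:crude} and Lemmas~\ref{lem:wait} and~\ref{lem:N}.
\item By Lemmas~\ref{lem:ready}, \ref{lem:N} and~\ref{lem:signals}, ready vertices cost $O(k^4n+k\cdot n\Delta/k)=O(n\Delta)$.
\item Each round costs a further $O(J\Lambda)=O(\Lambda^2)$ amortized time. By the count of rounds above, this totals $O(n\Delta)$.\qedhere
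\end{enumerate}
\end{proof}

\appendix
\section{Missing Proofs}

\subsection{Sampling}

\begin{lemma}\label{lem:sample}
Let $\xi_1,\dots,\xi_a$ be independent $0/1$ variables, each with mean $p$, and let $S_i=\xi_1+\dots+\xi_i$. Then $M=\max_{0\le i\le a}(pi/2-S_i)$ satisfies $\E[M]\le1$.
\end{lemma}

\begin{proof}
We have $\E[e^{p/2-\xi_i}]=e^{p/2}(1-p+p/e)\le e^{p/2-p(1-1/e)}\le1$. So $e^{pi/2-S_i}$ is a non-negative supermartingale starting at $1$. Stop it when it first reaches $e^x$. Markov's inequality then gives $\Pr[M\geq x]\le e^{-x}$. Integrating over $x\geq0$ proves the lemma.
\end{proof}

\subsection{Proof of the Data Structure}\label{app:ladder}

\begin{proof}[Proof of Lemma~\ref{lem:ladder}]
Let $\lambda=\lceil\log n\rceil$. Each level has a \emph{buffer}, which is a Fibonacci heap, and a collection of \emph{blocks}. A block is an unordered doubly linked list with a fixed \emph{trigger} value. One more Fibonacci heap holds all triggers, and another holds the $I+1$ buffer minima. The alarm is the smaller of the minima of these two heaps. Due items are kept in a separate list.

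To \emph{place} an item, put it on the due list if its key is at most $\tau$, and in the buffer of its level otherwise. When a buffer reaches $r\lambda$ items, we empty it and call its contents a \emph{batch}. By repeated median selection, we divide the batch into $r$ blocks of $\lambda$ items, so that no key in a block exceeds a key in the next. The trigger of a block is its minimum key at this moment.

\begin{description}
\item[Updates.] \op{Insert} places the item, and \op{Delete} removes it. A change of key removes the item and places it again at the same level. The one exception is a \op{Decrease} inside a buffer that does not make the item due, which is done in place. Thus keys never change inside a block.
\item[New clock.] First move all buffer items with key at most $\tau$ to the due list. Then, while some block has trigger at most $\tau$, take an item out of it, and delete the block once it is empty. The item goes to the due list if its key is at most $\tau$. Otherwise it ticks and is placed one level lower. New blocks have triggers above $\tau$, so this process ends.
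\item[Lifts.] Dissolve the buffers and blocks of levels $0,\dots,j$, and place their items at level $j+1$.
\end{description}
At the end of a round all triggers and buffer keys exceed $\tau$, so the alarm has the required properties. Level $0$ is emptied after every round, so nothing ticks there.

(a) After a tick at level $i$, an item can return to level $i$ only when an epoch of level $i-1$ ends. This happens once strictly inside an epoch of level $i$.

(b) An item never rises above the level at which it was inserted, so it has at most as many lifts as ticks. Hence there are at most $U+2T$ placements and at most $(U+2T)/(r\lambda)$ batches.

Consider a batch of level $i$. Its blocks can cause ticks during only one epoch $X$ of that level. Let its triggers be $a_1\le\dots\le a_r$. Blocks with triggers above $\tau_X$ cause no ticks. If $g$ is the last index with $a_g\le\tau_X$, then all keys in blocks before the $g$-th are at most $\tau_X$. So only the $g$-th block can cause false ticks, and the batch causes at most $\lambda$ of them.

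(c) If the clock equals the alarm and no item is due, then the alarm is a trigger, and its block is deleted in this round. There are at most $(U+2T)/\lambda$ blocks in all.

(d) Dividing a batch costs $O(\log r)$ per item. Inserting and deleting a trigger costs $O(\log n)$, which is $O(1)$ per item of the block. Insertions and decreases in a buffer take $O(1)$ amortized time, including the update of the heap of buffer minima.

Removing an individual item from a buffer costs $O(\log(r\lambda)+\log I)=O(\Lambda)$. This happens only for \op{Delete}, for \op{Increase}, or when an item becomes due. A due item must later be deleted or increased, so there are $O(D)$ such removals.

Emptying a buffer costs $O(1)$ per item plus $O(\Lambda)$. On average, lifts empty at most two levels per round. Summing these costs proves (d).
\end{proof}

\end{document}
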